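\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\QSt}{\operatorname{QSt}}
\newcommand{\QS}{\mathrm{Q}\Sigma}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\lo}{\operatorname{lo}}

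\begin{document}

\title[Periodic Orbits and Rational Connectedness]{Periodic Orbits in Hamiltonian Dynamics and Rational Connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Hamiltonian diffeomorphisms of closed symplectic manifolds which are covered by holomorphic spheres, but not connected by them. We prove the Conley conjecture for strongly non-degenerate Hamiltonian diffeomorphisms of $\CP^r\times K3$ and, more generally, of products of projective spaces with a large class of four-manifolds. We also show that a weakly monotone manifold admits no non-degenerate pseudo-rotations when its holomorphic spheres are locally trapped in the fibers of a fibration whose complex fiber dimension does not exceed the minimal Chern number. In particular, a projective threefold with zero first Betti number which carries such a pseudo-rotation is rationally connected. The key new tool is an index estimate derived from the determinant of the quantum Steenrod operation on an ideal in quantum cohomology.
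\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper we ask which closed symplectic manifolds can carry a Hamiltonian diffeomorphism with finitely many periodic orbits. Such manifolds are expected to contain many holomorphic spheres. We show that in a range of situations it is not enough to have a sphere through every point: the spheres must also connect the points with each other.

To be more precise, we prove two results. The first one, Theorem \ref{thm:conley}, asserts that every strongly non-degenerate Hamiltonian diffeomorphism of $\CP^r\times X$ has infinitely many periodic points, where $X$ is any symplectic four-manifold which is not rational or ruled and whose first Chern class is divisible by $r+1$. The simplest example is $S^2\times K3$. The second one, Theorem \ref{thm:pr}, concerns pseudo-rotations, i.e., maps with the least possible number of periodic points, and applies to a much wider class of manifolds. It implies that a projective threefold with $b_1=0$ which has a non-degenerate pseudo-rotation is rationally connected; see Corollary \ref{cor:rc}.

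Two mechanisms are known to force infinitely many periodic orbits. One of them is the presence of an orbit which is not required by Floer theory. This is the subject of the Hofer--Zehnder conjecture, modeled on a theorem of Franks, \cite{Fr}. For non-contractible orbits, results of this type were obtained in \cite{Gu,GG:nc} and then extended in \cite{Su} and \cite{BSWX}. For contractible orbits, the conjecture is known when the quantum cohomology is semisimple, \cite{Sh:HZ,AL}, and for toric manifolds, \cite{BX:toric}. The other mechanism is a shortage of holomorphic spheres. The Conley conjecture holds for aspherical, Calabi--Yau and negative monotone manifolds; see \cite{SaZ,Hi,Gi,GG:rev} and references therein. The Chance--McDuff conjecture predicts that it can fail only when some Gromov--Witten invariants are non-zero. In this direction, a manifold with a pseudo-rotation must be uniruled in the sense of quantum Steenrod operations. This was proved in the monotone case in \cite{CGG:St,Sh:St} and in general in \cite{BSWX}.

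Neither group of results applies to a manifold like $S^2\times K3$. It is simply connected, its quantum cohomology is not semisimple, and it is uniruled in every sense of the word. On the other hand, the standard manifolds with pseudo-rotations, such as toric and flag manifolds, are rationally connected. Our theorems are evidence that rational connectedness is the relevant condition.

We do not settle this question in general, nor do we prove the Hofer--Zehnder conjecture. Our results require non-degeneracy and an inequality involving the minimal Chern number. For threefolds fibered over a curve of positive genus, the method leaves a borderline case open. Remark \ref{rmk:limits} explains where these restrictions enter.

The proofs combine filtered Floer cohomology with the $\Z/p$-equivariant pair-of-pants product of Seidel and Shelukhin--Zhao, \cite{Se,ShZ}, and with the quantum Steenrod operations, \cite{Wi,SW}. The idea of comparing these two structures goes back to \cite{CGG:St,Sh:St}. In the earlier applications to dynamics that we know of, the comparison involves one class with undeformed Steenrod power, usually the point class; see also \cite{BSWX}. Here the point class is deformed, and the argument has three parts.

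The main new part is an estimate for a whole ideal rather than for one class. The class $\beta$ of a fiber generates an ideal preserved by the quantum Steenrod operation. We never compute the operation on this ideal, because the leading term of its determinant is classical. Comparing the determinant with the local contributions of periodic orbits, we find an elliptic orbit which carries a class in the ideal and looks, for some iteration, like a minimum of a small Hamiltonian.

Secondly, the dual orbit, a maximum, factors without loss of action as a product of two very high iterates, one positive and one negative. This relies on the zero-energy curves studied in \cite{CGG:hol}. Finally, for a pseudo-rotation, multiplication by $\beta$ lowers the action of high iterates by an arbitrarily large amount. These three facts are incompatible.

The paper is laid out as follows. The conventions and the main results are in Section \ref{sec:results}. In Section \ref{sec:det} we collect the Floer theoretic input and prove the determinant estimate. The theorems are proved in Section \ref{sec:proofs}.

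\section{Main results}
\label{sec:results}

\subsection{Conventions and notation}
\label{sec:conv}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold with minimal Chern number $N$. We always assume that $M$ is \emph{weakly monotone}, \cite{HS}. In other words, $[\omega]=\lambda c_1(TM)$ on $\pi_2(M)$ for some $\lambda\geq 0$, or $N\geq n-2$. (The latter includes the case $N=\infty$, where $c_1(TM)$ vanishes on $\pi_2(M)$.) Every manifold of dimension at most six is weakly monotone.

A Hamiltonian diffeomorphism $\varphi$ is \emph{strongly non-degenerate} if all its iterates are non-degenerate. We call $\varphi$ a \emph{pseudo-rotation} if it is strongly non-degenerate and has exactly $\dim \Ho^*(M;\Q)$ periodic points. The Conley--Zehnder index $\mu(\bar x)$ of a capped orbit is normalized to equal $n$ at a non-degenerate maximum of a small autonomous Hamiltonian. The mean index is denoted by $\Delta(\bar x)$; see \cite{SaZ}.

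A closed connected submanifold $F\subset M$ of codimension $2s>0$ is called a \emph{saturated fiber} if, for some compatible almost complex structure $J$,
\begin{itemize}
\item there are a neighborhood $U$ of $F$ and a proper $J$-holomorphic submersion $\pi\colon U\to B$ onto an open ball $B\subset\C^s$ with $F=\pi^{-1}(0)$, and
\item every $J$-holomorphic sphere which meets $F$ is contained in $F$.
\end{itemize}

\subsection{Results}
\label{sec:statements}

We begin with the Conley conjecture. In this statement, blow-ups of rational and ruled manifolds are counted as rational or ruled.

\begin{Theorem}
\label{thm:conley}
Let $r\geq 1$ and let $X$ be a closed symplectic four-manifold, neither rational nor ruled, such that $c_1(TX)$ is divisible by $r+1$ on $\pi_2(X)$. Equip $M=\CP^r\times X$ with a product symplectic form. Then every strongly non-degenerate Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
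\end{Theorem}

Thus the theorem applies to $\CP^r\times K3$ for every $r$, and to $S^2\times X$ for every spin $X$ which is not rational or ruled. There is no restriction on the cohomology class of the symplectic form on $X$ or on the size of the first factor.

For pseudo-rotations, no product structure is needed.

\begin{Theorem}
\label{thm:pr}
Assume that $M$ contains a saturated fiber of dimension $2r$ with $r\leq N$. Then $M$ has no pseudo-rotations.
\end{Theorem}

The case $r=0$ is the non-degenerate version of the uniruledness theorem from \cite{BSWX}. When $r=1$, the condition $r\leq N$ holds automatically.

Projective manifolds provide a natural source of saturated fibers. Every smooth complex projective variety $M$ has a maximal rationally connected fibration $M\dashrightarrow Z$. This map is proper and holomorphic on a Zariski open set, and a rational curve meeting a very general fiber lies in that fiber; see \cite{Ca,KMM} or \cite[Sect.\ IV.5]{Ko}. The base $Z$ is a point exactly when $M$ is rationally connected. Otherwise, a very general fiber is a saturated fiber for every K\"ahler form on $M$.

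\begin{Corollary}
\label{cor:rc}
Let $M$ be a smooth projective variety of complex dimension $n$ with a K\"ahler form and with $N\geq n-2$. Assume that $M$ has a pseudo-rotation. Then either $M$ is rationally connected, or $N=n-2$ and $Z$ is a curve of positive genus. In particular, a projective threefold with $b_1=0$ which has a pseudo-rotation is rationally connected.
\end{Corollary}

\begin{Example}
There are no pseudo-rotations on a projective threefold birational to a conic bundle over a non-ruled surface. The same is true for $S^2\times X$, where $X$ is a projective Calabi--Yau threefold. All these manifolds are uniruled, and many of them are simply connected.
\end{Example}

\begin{Remark}
The proof of Theorem \ref{thm:pr} uses only that $\varphi$ has finitely many periodic points and that the Floer differential of its iterates vanishes. Elliptic orbits all have the same parity of the index. Hence, on a manifold as in that theorem, a strongly non-degenerate Hamiltonian diffeomorphism all of whose periodic points are elliptic has infinitely many of them.
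\end{Remark}

\section{The determinant estimate}
\label{sec:det}

In this section $\varphi$ is a strongly non-degenerate Hamiltonian diffeomorphism of $M$ with finitely many periodic points, and $p$ is a fixed odd prime. The only property of $N$ used below is that it divides $c_1(TM)$ on $\pi_2(M)$. Accordingly, if $N=\infty$ we replace it by $n$.

\subsection{Preliminaries: indices of the iterates}
\label{sec:index}

Passing to an iterate, we may assume that for every $k\neq 0$ the contractible $k$-periodic orbits are exactly the iterates $x^k$, where $x$ ranges over the finite set $\PP$ of contractible one-periodic orbits. Fix a capping $\bar x$ of every $x\in\PP$.

Let $e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_e}$ be the unit eigenvalues of the first kind of $d\varphi$ at $x$. Here $0\leq e\leq n$ and all $\alpha_j$ are irrational. Following the terminology of orbifold cohomology, we define the \emph{age} of $x^k$ as
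\begin{equation}
\label{eq:age}
a_k(x):=\frac{n+k\Delta(\bar x)-\mu(\bar x^k)}{2}
=\sum_{j=1}^e\{k\alpha_j\}+\frac{n-e}{2}.
\end{equation}
The braces denote the fractional part, and the second equality is the standard iteration formula; see \cite{SaZ}. Like the augmented action of \cite{GG:nc}, the age does not depend on the capping. We grade $x^k$ by
\[
|x|_k:=n-\mu(\bar x^k)=2a_k(x)-k\Delta(\bar x) \pmod{2N}.
\]

When $e=n$, let $G_x\subset\R^n/\Z^n$ be the closure of the group generated by $\alpha=(\alpha_1,\dots,\alpha_n)$. Choose $\epsilon_0\in(0,1/2)$ so small that, for every such $x$, if a vector $\xi\in(-\epsilon_0,\epsilon_0)^n$ projects into $G_x$, then so does the line $\R\xi$. We say that $x$ is a \emph{maximum at time $k$} if $e=n$ and $\{k\alpha_j\}<\epsilon_0$ for all $j$. It is a \emph{minimum at time $k$} if it is a maximum at time $-k$.

Fix $\epsilon>0$ with $p\epsilon<\epsilon_0$ and $2(n+N)\epsilon<1$. An integer $k\geq 1$ is \emph{recurrent} if, for all $x\in\PP$, the numbers $k\alpha_j$ and $k\Delta(\bar x)/2N$ are within $\epsilon$ of integers. Recurrent integers exist by Dirichlet's theorem. For such $k$, set
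\[
m(x)=2\,\#\big\{j\mid \{k\alpha_j\}>1/2\big\}+n-e\in\{0,1,\dots,2n\}.
\]
Then $m(x)=0$ exactly for maxima at time $k$, and $m(x)=2n$ exactly for minima. Furthermore, $|2a_k(x)-m(x)|<2n\epsilon$ and $2a_{pk}(x)-m(x)=p\big(2a_k(x)-m(x)\big)$. Therefore,
\begin{equation}
\label{eq:m}
m(x)\equiv |x|_k \pmod{2N}
\quad\text{and}\quad
p\,a_k(x)-a_{pk}(x)=\frac{p-1}{2}\,m(x).
\end{equation}

\subsection{Floer cohomology of the iterates}
\label{sec:floer}

Let $\Lambda$ be the universal Novikov field over $\F_p$ in the variable $T$, with valuation $\val$, valuation ring $\Lambda_0$ and maximal ideal $\fm$. The valuation of a vector in a free module with a preferred basis is the least valuation of its coordinates. We write $\QH=\Ho^*(M;\Lambda)$ for the small quantum cohomology, graded modulo $2N$, with product $*$ and Poincar\'e pairing $\langle\,,\rangle$.

For $k\neq 0$, let $C_k$ be the Floer complex of $\varphi^k$. It is the free $\Lambda_0$-module with basis $\PP$, graded by $|x|_k$, and its differential $\p$ of degree one counts Floer cylinders with weight $T^{\text{energy}}$. In particular, $\p\equiv 0$ modulo $\fm$. Set $C_0=\Ho^*(M;\Lambda_0)$. The PSS isomorphism identifies $\Ho(C_k)\otimes\Lambda$ with $\QH$. For $v\in\QH$, let $\val_k(v)$ be the largest valuation of a cocycle in $C_k\otimes\Lambda$ representing $v$. Up to sign, this is the spectral invariant.

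By \cite{UZ}, the complex $C_k$ has a homogeneous basis $f_j,g_j,z_i$ with
\begin{equation}
\label{eq:normal}
\p f_j=T^{b_j}g_j,\quad b_j>0,\quad 1\leq j\leq\rho,
\qquad\text{and}\qquad \p z_i=0 .
\end{equation}
The torsion of $\Ho(C_k)$ is $\bigoplus_j\Lambda_0/T^{b_j}\Lambda_0$. The number $\rho=\big(|\PP|-\dim\QH\big)/2$ is independent of $k$. We set $b(k)=\min_j b_j$, and $b(k)=\infty$ if $\rho=0$.

We will use the following standard facts; see, e.g., \cite{HS,MS,UZ,Sh:HZ,BX}.

\begin{itemize}
\item[(F1)] The complexes $C_k$ and $C_{-k}$ are dual, with dual orbit bases up to signs, and the induced pairing on $\QH$ is $\langle\,,\rangle$. In particular, $b(-k)=b(k)$.

\item[(F2)] There are pair-of-pants chain maps $C_k\otimes C_l\to C_{k+l}$. They turn $\bigoplus_{k\in\Z}\Ho(C_k)$ into an associative unital algebra and induce $*$ on $\QH$.

\item[(F3)] If $k$, $l$, $k+l$ are non-zero and $a_k(x)+a_l(x)=a_{k+l}(x)$, then $x\cdot x\equiv\pm x$ modulo $\fm$ in $C_{k+l}$.

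\item[(F4)] There is a constant $L>0$ such that $|\val_k(v)-\val_l(v)|\leq L|k-l|$ for all $v\neq0$. If $\rho>0$ and $k,l\neq 0$, we also have $|b(k)-b(l)|\leq L|k-l|$.

\item[(F5)] Let $\beta\in\Ho^*(M;\F_p)$ be a non-zero class of positive degree and let $k\neq 0$. Then
\[
\nu(k):=\min_{v\neq 0}\big(\val_k(\beta*v)-\val_k(v)\big)>0 .
\]
\end{itemize}

Item (F5) is the Lusternik--Schnirelmann inequality from \cite{GG:ai}. For (F3), see \cite{Se,CGG:hol}. Modulo $\fm$, only the zero-energy curve at $x$ contributes to the product. Its index is $2\big(a_{k+l}(x)-a_k(x)-a_l(x)\big)$, and its linearized operator is injective by the energy identity, whatever the signs of $k$ and $l$. Hence the curve is regular when the index is zero.

\subsection{The equivariant product}
\label{sec:equiv}

Let $R$ be the ring of series $\sum_{i\geq 0}\lambda_iu^i$ with $\lambda_i\in\Lambda_0$ and $\val\lambda_i\to\infty$, and put $R_\Lambda=R\otimes_{\Lambda_0}\Lambda$. The Gauss valuation $\min_i\val\lambda_i$ extends to the fraction field $K$ of $R$, with residue field $\F_p(u)$. A basis of a vector space $K^q$ is \emph{orthonormal} if its elements have valuation zero and their reductions form a basis of $\F_p(u)^q$.

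For a non-zero vector $\xi\in R_\Lambda^q$, the reduction of $T^{-\val\xi}\xi$ is a non-zero vector over $\F_p[u]$. Let $\ord\xi\geq0$ be its order of vanishing at $u=0$. Clearly,
\begin{equation}
\label{eq:ord}
\ord(\delta\xi)=\ord\delta+\ord\xi\quad\text{for all non-zero }\delta\in R_\Lambda .
\end{equation}

We write $\Ho^*(B\Z/p;\F_p)=\F_p[u]\langle\theta\rangle$, where $|u|=2$ and $|\theta|=1$. A homogeneous class $a\in\QH$ gives rise to an $R_\Lambda\langle\theta\rangle$-linear operator $\QS_a$ on $\Ho^*(M;\F_p)\otimes R_\Lambda\langle\theta\rangle$, and the quantum Steenrod power of $a$ is $\QSt(a)=\QS_a(1)$. By \cite[Sect.\ 1]{SW},
\begin{equation}
\label{eq:SW}
\QS_1=\mathrm{id},\qquad \QS_a\circ\QS_{a'}=\pm\QS_{a*a'} .
\end{equation}
The map $\QSt$ is additive, and $\QSt(\lambda a)=\lambda^p\QSt(a)$ for $\lambda\in\Lambda$. For $a\in\Ho^j(M;\F_p)$, it reduces modulo $\fm$ to the classical total power:
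\begin{equation}
\label{eq:classical}
\QSt(a)\equiv \gamma\, u^{j(p-1)/2}a+(\text{terms with classes of degree}>j) \pmod\fm .
\end{equation}
Here and below $\gamma$ stands for some non-zero element of $\F_p$.

For $k\geq1$, denote by $(C_k^{\otimes p})_{eq}=C_k^{\otimes p}\otimes R\langle\theta\rangle$ the equivariant complex of the cyclic permutation action. Equivariant Floer theory provides the following data, where $\iota\in\{0,1\}$.

\begin{itemize}
\item[(E1)] A complex $(E_k,d)$, which is a free $R$-module with basis $\theta^\iota x$, $x\in\PP$. Setting $u=\theta=0$ gives a chain map $E_k\to C_{pk}$.

\item[(E2)] An $R$-linear chain map $P\colon (C_k^{\otimes p})_{eq}\to E_k$. Modulo $\fm$, it vanishes on $\theta^\iota x_1\otimes\dots\otimes x_p$ unless all the orbits $x_i$ are equal, and
\[
P(\theta^\iota x^{\otimes p})\equiv\gamma\,u^{p\,a_k(x)-a_{pk}(x)}\,\theta^\iota x \pmod\fm .
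\]

\item[(E3)] An $R_\Lambda$-linear isomorphism $\Psi\colon\Ho(E_k\otimes\Lambda)\to\Ho^*(M;\F_p)\otimes R_\Lambda\langle\theta\rangle$, which becomes the PSS identification when $u=\theta=0$. For every homogeneous cocycle $c\in C_k$,
\[
\Psi\big[P(\theta^\iota c^{\otimes p})\big]=\gamma\,\theta^\iota\QSt([c]).
\]
\end{itemize}

The complex and the product are constructed in \cite{Se,ShZ,Sh:HZ}, in the weakly monotone case in \cite{Su,AL}, and in general in \cite{BX}. In (E2), only zero-energy curves contribute modulo $\fm$. The exponent of $u$ is dictated by the grading and \eqref{eq:age}, and the fact that the coefficient is non-zero is the local invertibility theorem of \cite{ShZ}. Property (E3) is the compatibility of the two power operations, \cite{Wi,BX}; see also \cite[Sect.\ 2 and App.\ A]{BSWX}. All matrix entries lie in $R_\Lambda$, rather than just in $\Lambda[[u]]$. Indeed, by Gromov compactness only finitely many homotopy classes of curves occur below a given energy, and the class determines the power of $u$.

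The next two lemmas are a form of the Smith inequality from \cite{Sh:HZ}. For $c=\sum c_xx\in C_k$ with $c_x\equiv\bar c_x\in\F_p$ modulo $\fm$, set
\[
D^\iota(c)=\sum_x\bar c_x\,P(\theta^\iota x^{\otimes p})\bmod\fm .
\]

\begin{Lemma}
\label{lemma:basis}
Given a basis \eqref{eq:normal} of $C_k$, put $\hat z_i^\iota=P(\theta^\iota z_i^{\otimes p})$ and $\hat g_j^\iota=P(\theta^\iota g_j^{\otimes p})$. There are elements $\hat f_j^\iota\in E_k$ with $d\hat f_j^\iota=T^{pb_j}\hat g_j^\iota$. Modulo $\fm$, we have
\[
\hat z_i^\iota\equiv D^\iota(z_i),\qquad
\hat g_j^\iota\equiv D^\iota(g_j),\qquad
\hat f_j^\iota\equiv\gamma\,u^{(p-1)/2}D^\iota(f_j).
\]
These elements form an orthonormal basis of $E_k\otimes K$.
\end{Lemma}

\begin{proof}
The first two congruences follow from (E2), since $\bar c_x^{\,p}=\bar c_x$.

Let $A$ be the acyclic complex over $\F_p$ with basis $f$ and $\p f$. Then $(A^{\otimes p})_{eq}$ is acyclic, and hence $\theta^\iota(\p f)^{\otimes p}$ has a homogeneous primitive. For degree reasons, this primitive is
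\[
\gamma'u^{(p-1)/2}\theta^\iota f^{\otimes p}+(\text{terms containing a factor }\p f),\qquad \gamma'\in\F_p .
\]
We claim that $\gamma'\neq 0$. The tensors containing a factor $\p f$ span a subcomplex $A'\subset A^{\otimes p}$. The quotient of $A'$ by the line spanned by $(\p f)^{\otimes p}$ consists of free $\F_p[\Z/p]$-modules. Thus the inclusion of this line induces an isomorphism in equivariant cohomology once $u$ is inverted. So $\theta^\iota(\p f)^{\otimes p}$ is not exact in $A'_{eq}$, which proves the claim.

Now map $A$ to $C_k$ by $f\mapsto f_j$, and let $\hat f_j^\iota$ be the image of the primitive under $P$. Since $\p f_j=T^{b_j}g_j$ and $b_j>0$, this element has the required properties. Finally, the maps $D^\iota$ are diagonal with non-zero entries, and so the reductions form a basis over $\F_p(u)$.
\end{proof}

For $c>0$ and $j\geq1$, put $I_j(c)=[p^j,(1+c)p^j]$.

\begin{Lemma}
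\label{lemma:bars}
Let $c>0$ be sufficiently small and let $l$ be a fixed integer. Then $b(q+l)\to\infty$ as $j\to\infty$, uniformly in $q\in I_j(c)$.
\end{Lemma}

\begin{proof}
We may assume that $\rho>0$. By Lemma \ref{lemma:basis}, the matrix of $d$ in one orthonormal basis, and hence in any, has valuation $p\,b(k)$. Setting $u=\theta=0$, we obtain $b(pk)\geq p\,b(k)$. Thus $b(p^j)\geq p^jb(1)$. By (F4), any $c<b(1)/L$ will do.
\end{proof}

\subsection{Maxima}
\label{sec:max}

\begin{Lemma}
\label{lemma:max}
Let $x$ be a maximum at time $k\neq0$.
\begin{enumerate}
\item[(a)] For every $c>0$ and all large $j$, there is an integer $q\in I_j(c)$ such that $x$ is a maximum at times $q$ and $k-q$, and $x\cdot x\equiv\pm x$ modulo $\fm$ for the product $C_q\otimes C_{k-q}\to C_k$.
\item[(b)] There is a homogeneous cocycle in $C_k$ congruent to $x$ modulo $\fm$.
\end{enumerate}
\end{Lemma}

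\begin{proof}
Let $\xi=(\{k\alpha_1\},\dots,\{k\alpha_n\})$. By the choice of $\epsilon_0$, the vector $\xi/2$ projects into $G_x$. The rotation of $G_x$ by $\alpha$ is minimal. Hence the integers $q$ with $0<\{q\alpha_i\}<\xi_i$ for all $i$ occur with bounded gaps. For such $q$, we have $\{q\alpha_i\}+\{(k-q)\alpha_i\}=\xi_i$. Now (a) follows from \eqref{eq:age} and (F3).

To prove (b), take $c$ as in Lemma \ref{lemma:bars} and consider the product $y=x\cdot x\in C_k$ from (a). By the Leibniz rule, $\p y$ has valuation at least $\min\{b(q),b(q-k)\}$. When $j$ is large, this is greater than all the exponents in \eqref{eq:normal} for $C_k$. Then $\p y=\p y'$ for a homogeneous $y'\equiv0$ modulo $\fm$, and $\pm(y-y')$ is the required cocycle.
\end{proof}

\subsection{Inert classes}
\label{sec:inert}

Let us call a non-zero class $\beta\in\Ho^{2s}(M;\F_p)$ with $s>0$ \emph{inert} if
\[
\beta*a=\beta\cup a\quad\text{and}\quad \QS_\beta(a)=\pm u^{s(p-1)}\beta\cup a\qquad\text{for all }a .
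\]
We will see in Section \ref{sec:fiber} that the class of a saturated fiber is inert. By \eqref{eq:SW}, an inert class satisfies
\begin{equation}
\label{eq:inert}
\QSt(\beta*a)=\pm u^{s(p-1)}\beta\cup\QSt(a).
\end{equation}
In particular, the ideal $V=\beta*\QH=\beta\cup\QH$ is preserved by $\QSt$, in the sense that $\QSt(V)\subset V\otimes_\Lambda R_\Lambda\langle\theta\rangle$. The following proposition is the key result of this section.

\begin{Proposition}
\label{prop:det}
Let $\beta$ be an inert class of degree $2s$ and let $k$ be recurrent. Assume that one of the following two conditions holds:
\begin{enumerate}
\item[(i)] $\rho=0$ and $s\geq n-N$;
\item[(ii)] $N\geq n-1$.
\end{enumerate}
Then there are a cocycle $z\in C_k$ with $[z]\in V$ and an orbit $x$, which is a minimum at time $k$, such that the coefficient of $x$ in $z$ is non-zero modulo $\fm$.
\end{Proposition}

\begin{proof}
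Note that $s\geq n-N$ in both cases. For a residue $\sigma$ modulo $2N$, let $\hi(\sigma)$ be the largest integer less than $2n$ in the class $\sigma$, and let $\lo(\sigma)$ be the smallest positive integer in this class.

\smallskip
\emph{Step 1: A suitable basis.} By Lemma \ref{lemma:max}, the reduction of $\ker\p$ modulo $\fm$ contains every maximum at time $k$. Hence $\ker\p$ has a complement in $C_k$ spanned by orbits none of which is a maximum. Choose the basis \eqref{eq:normal} with all $f_j$ in this complement, and so that the classes $[z_1],\dots,[z_h]$ form a basis of $V$.

A minimum at time $k$ is a maximum at time $-k$, and so it is the reduction of a cocycle in $C_{-k}$. This cocycle pairs to zero with every $g_j$. Therefore, no minimum occurs in the reduction of $g_j$.

Arguing by contradiction, suppose that no minimum occurs in the reductions of $z_1,\dots,z_h$ either. Then, by \eqref{eq:m}, an orbit $x$ occurring in the reduction of $z_i$, $i\leq h$, or of $g_j$ satisfies $m(x)\leq\hi(|z_i|)$ or $m(x)\leq\hi(|g_j|)$, respectively. An orbit occurring in $f_j$ satisfies $m(x)\geq\lo(|f_j|)$.

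\smallskip
\emph{Step 2: The local contributions.} In the exterior algebra of the free $R$-module $E_k$, put
\[
\zeta=\bigwedge_{i\leq h,\ \iota}\hat z_i^\iota,\qquad
\eta=\bigwedge_{j,\,\iota}\hat g_j^\iota,\qquad
\xi=\bigwedge_{j,\,\iota}\hat f_j^\iota ,
\]
where $\eta=\xi=1$ if $\rho=0$. By Lemma \ref{lemma:basis}, the reductions of $\zeta\wedge\eta$ and $\xi$ are non-zero. By (E2) and \eqref{eq:m}, the map $D^\iota$ sends $x$ to $\gamma\,u^{(p-1)m(x)/2}\theta^\iota x$. The order of a non-zero polynomial vector does not exceed its degree. Thus Step 1 gives
\begin{align}
\ord(\zeta\wedge\eta)&\leq(p-1)\Big(\sum_{i\leq h}\hi(|z_i|)+\sum_j\hi(|g_j|)\Big),\label{eq:upper}\\
\ord\xi&\geq(p-1)\sum_j\big(\lo(|f_j|)+1\big).\label{eq:lower}
\end{align}

\smallskip
\emph{Step 3: The determinant.} Let $v_1,\dots,v_h$ be a $\Z$-homogeneous basis of $\beta\cup\Ho^*(M;\F_p)$. The classes $\theta^\iota v_i$ form a basis of $V\otimes R_\Lambda\langle\theta\rangle$ over $R_\Lambda$. Consider the matrix which expresses the classes $\theta^\iota\QSt(v_i)$ in this basis. It has entries in $R$, and by \eqref{eq:classical} its reduction is triangular with diagonal entries $\gamma\,u^{|v_i|(p-1)/2}$.

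Replacing the $v_i$ by the $[z_i]$ in the argument of $\QSt$ multiplies the determinant by an element of $\Lambda\setminus\{0\}$. Hence, by (E3), the matrix expressing the classes $\Psi[\hat z_i^\iota]$, $i\leq h$, in the basis $\theta^\iota v_i$ has determinant $\delta\in R_\Lambda$ with
\begin{equation}
\label{eq:delta}
\ord\delta=(p-1)\sum_i|v_i| .
\end{equation}

Choose cocycles in $E_k\otimes\Lambda$ representing the classes $\Psi^{-1}(\theta^\iota v_i)$, and let $W$ be their exterior product. Every coboundary lies in the $K$-span of the $\hat g_j^\iota$. Therefore,
\begin{equation}
\label{eq:wedge}
\zeta\wedge\eta=\delta\,W\wedge\eta .
\end{equation}

We claim that $\ord(W\wedge\eta)\geq\ord\xi$. Consider the linear map
\[
\Phi\colon\textstyle\bigwedge^{2\rho}E_k\otimes\Lambda\to\bigwedge^{2h+2\rho}E_k\otimes\Lambda,\qquad
\Phi(\kappa)=W\wedge\big(\bigwedge^{2\rho}d\big)(\kappa).
\]
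Its entries are in $R_\Lambda$, and $\Phi(\xi)$ is a power of $T$ times $W\wedge\eta$. Rescale $\Phi$ by a power of $T$ so that it has valuation zero, and let $\bar\Phi\neq0$ be its reduction, a matrix over $\F_p[u]$. The monomials in the basis from Lemma \ref{lemma:basis} form an orthonormal basis of $\bigwedge^{2\rho}E_k\otimes K$. The map $\Phi$ vanishes on all of them other than $\xi$, because each of the others contains a cocycle. It follows that $\bar\Phi(\bar\xi)\neq0$, where $\bar\xi$ is the reduction of $\xi$. This vector is the reduction of a rescaling of $W\wedge\eta$, and it is divisible by $u^{\ord\xi}$. The claim is proved.

Combining the claim with \eqref{eq:ord} and \eqref{eq:upper}--\eqref{eq:wedge}, we arrive at
\begin{equation}
\label{eq:main}
\sum_{i\leq h}\hi(|z_i|)+\sum_j\hi(|g_j|)\ \geq\ \sum_i|v_i|+\sum_j\big(\lo(|f_j|)+1\big).
\end{equation}

\smallskip
\emph{Step 4: Counting the degrees.} The sums over $j$ are empty in case (i). In case (ii), the number $\lo(|f_j|)+1$ is congruent to $|g_j|$ modulo $2N$, and
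\[
\lo(|f_j|)+1+2N\geq 2+2N\geq 2n .
\]
Hence $\hi(|g_j|)\leq\lo(|f_j|)+1$. In both cases, \eqref{eq:main} implies that
\[
\sum_i\hi(|z_i|)\geq\sum_i|v_i| .
\]
The $[z_i]$ and the $v_i$ are homogeneous bases of the same graded space, so the left-hand side equals $\sum_i\hi(|v_i|)$. We have $2n-2N\leq 2s\leq|v_i|\leq2n$. Thus $\hi(|v_i|)=|v_i|$ when $|v_i|<2n$, and $\hi(|v_i|)=|v_i|-2N$ when $|v_i|=2n$. The second possibility does occur, by Poincar\'e duality, since $\beta\neq0$. This contradiction proves the proposition.
\end{proof}

We will use the proposition in the following form.

\begin{Corollary}
\label{cor:factor}
Let $\beta$ be an inert class such that (i) or (ii) holds, and let $c>0$. There are an integer $k\geq1$ and a class $a\in\QH$ with the following property. For every large $j$, there exist $q\in I_j(c)$ and homogeneous cocycles $v\in C_q$ and $w\in C_{-k-q}$ such that
\begin{equation}
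\label{eq:factor}
\val\big\langle a,\ \beta*[v]*[w]\big\rangle=0 .
\end{equation}
\end{Corollary}

\begin{proof}
Take $k$, $z$ and $x$ from Proposition \ref{prop:det}, and write $[z]=\beta*a$. The orbit $x$ is a maximum at time $-k$. Choose $q$ by Lemma \ref{lemma:max}(a). Then $x$ is a maximum at times $q$ and $-k-q$, and Lemma \ref{lemma:max}(b) provides cocycles $v$ and $w$ congruent to $x$. We have $v\cdot w\equiv\pm x$ in $C_{-k}$. By (F1), the pairing of $z$ with $v\cdot w$ has valuation zero, and this pairing is $\pm\langle a,\beta*[v]*[w]\rangle$.
\end{proof}

The last ingredient is the growth of the numbers $\nu(k)$ from (F5).

\begin{Lemma}
\label{lemma:drop}
Let $\beta$ be inert and let $\rho=0$. If $c>0$ is sufficiently small, then $\nu(q)\to\infty$ as $j\to\infty$, uniformly in $q\in I_j(c)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lemma:basis}, $d=0$. Thus $\Psi$ turns the cup product with $\beta$ into an $R_\Lambda$-linear endomorphism $S$ of $E_k\otimes\Lambda$. For $x\in\PP$, let $y\in C_k$ represent $\beta*[x]$, so that $\val y\geq\nu(k)$. By (E3) and \eqref{eq:inert},
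\[
u^{s(p-1)}S\big(P(\theta^\iota x^{\otimes p})\big)=\gamma\,P(\theta^\iota y^{\otimes p}).
\]
The right-hand side has valuation at least $p\,\nu(k)$. Furthermore, $\val u=0$, and the elements $P(\theta^\iota x^{\otimes p})$ form an orthonormal basis. Hence all entries of $S$ in the basis $\theta^\iota x$ have valuation at least $p\,\nu(k)$.

When $u=\theta=0$, the operator $S$ becomes multiplication by $\beta$ on $C_{pk}\otimes\Lambda=\QH$. Therefore $\nu(pk)\geq p\,\nu(k)$, and $\nu(p^j)\geq p^j\nu(1)$. By (F4), $|\nu(k)-\nu(l)|\leq2L|k-l|$. Since $\nu(1)>0$ by (F5), any $c<\nu(1)/2L$ will do.
\end{proof}

\section{Proofs}
\label{sec:proofs}

\subsection{The class of a saturated fiber}
\label{sec:fiber}

A saturated fiber $F$ is a symplectic submanifold, and hence its homology class is not torsion. So its Poincar\'e dual $\beta\in\Ho^{2s}(M;\F_p)$ is non-zero when $p$ is large.

\begin{Proposition}
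\label{prop:fiber}
For such an odd prime $p$, the class $\beta$ is inert.
\end{Proposition}

\begin{proof}
Let us recall the definition of $\QS_\beta$ from \cite{SW}. Fix a spherical class $A$ and consider the maps $\sigma\colon\CP^1\to M$ in this class which solve $\bar\p_{J'}\sigma=Y$. Here $J'$ is a generic almost complex structure and $Y$ is a generic inhomogeneous term, depending equivariantly on a point of a finite-dimensional approximation of $E\Z/p$. Evaluation at the $p$th roots of unity, at $0$ and at $\infty$ gives an equivariant pseudo-cycle in $M^p\times M\times M$. The contribution of $A$ to $\langle\QS_\beta(a),a'\rangle$ is the value of the equivariant class $\beta^{\otimes p}\otimes a\otimes a'$ on this pseudo-cycle. It is independent of $(J',Y)$.

Let $J$ and $\pi\colon U\to B$ be as in the definition of a saturated fiber, and fix a smaller closed ball $B'\subset B$ centered at the origin. We take $(J',Y)$ close to $(J,0)$ and such that, over $B'$, the map $\pi$ is $J'$-holomorphic and $Y$ is tangent to the fibers. These conditions are compatible with transversality. Indeed, a curve not contained in $\pi^{-1}(B')$ is controlled by perturbations supported outside this set. A curve contained in $\pi^{-1}(B')$ has constant projection. In the horizontal direction, its linearized operator is the surjective operator $\bar\p$ on the trivial bundle $\C^s$, and so vertical perturbations suffice. The same applies to the spheres which can bubble off.

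A stable $J$-holomorphic map of genus zero which meets $F$ lies in $F$. By Gromov compactness, there is therefore an open ball $B''\subset B'$ about the origin with the following property, once $(J',Y)$ is close enough to $(J,0)$. Every solution in the class $A$, and every limit of such solutions, which meets $\pi^{-1}(\overline{B''})$ is contained in $\pi^{-1}(B')$, and hence in one fiber of $\pi$.

It follows that the pseudo-cycle and its limit set lie in the closed invariant set $\Sigma_1\cup\Sigma_2\subset M^{p+2}$. Here $\Sigma_1$ consists of the tuples contained in one fiber over $\overline{B''}$, and $\Sigma_2$ of the tuples with no entry over $B''$.

The class $\beta$ is the pull-back of the Thom class $\tau$ of the origin in $\C^s$, supported in $B''$. Likewise, $\beta^{\otimes p}$ is the pull-back of the equivariant Thom class $\tau^{\otimes p}$ of the origin in $(\C^s)^p$. The restriction of $\tau^{\otimes p}$ to the diagonal is $\tau$ times the Euler class of the normal representation, which is
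\[
\big((p-1)!\,u^{p-1}\big)^s=\pm u^{s(p-1)} .
\]
Thus the classes $\beta^{\otimes p}\otimes a\otimes a'$ and $\pm u^{s(p-1)}\,1\otimes(\beta\cup a)\otimes a'$ have the same restriction to $\Sigma_1\cup\Sigma_2$, and hence to some neighborhood of this set. Summing over $A$ and using \eqref{eq:SW}, we obtain
\[
\QS_\beta(a)=\pm u^{s(p-1)}\QS_1(\beta\cup a)=\pm u^{s(p-1)}\beta\cup a .
\]
The same argument with one marked point in place of the $p$ roots of unity shows that $\beta*a=1*(\beta\cup a)=\beta\cup a$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:pr} and Corollary \ref{cor:rc}}
\label{sec:pf-pr}

Both main theorems reduce to the following statement.

\begin{Proposition}
\label{prop:final}
Let $\varphi$ be as in Section \ref{sec:det} and let $\beta$ be an inert class of degree $2s\geq 2(n-N)$. Then $\rho>0$.
\end{Proposition}

\begin{proof}
Assume that $\rho=0$. Take $c$ as in Lemma \ref{lemma:drop} and apply Corollary \ref{cor:factor}. We have $\val_q[v]\geq0$ and $\val_{-k-q}[w]\geq0$. By (F2) and the definition of $\nu$,
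\[
\val_{-k}\big(\beta*[v]*[w]\big)\geq\val_q\big(\beta*[v]\big)+\val_{-k-q}[w]\geq\nu(q).
\]
Together with (F1), this shows that the left-hand side of \eqref{eq:factor} is at least $\val_k(a)+\nu(q)$. Here $k$ and $a$ are fixed, while $\nu(q)\to\infty$ as $j\to\infty$. This contradicts \eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pr}]
Let $\varphi$ be a pseudo-rotation, and choose $p$ as in Proposition \ref{prop:fiber}. Then $\beta$ is inert and $s=n-r\geq n-N$. On the other hand,
\[
|\PP|\leq\dim\Ho^*(M;\Q)\leq\dim\Ho^*(M;\F_p),
\]
and hence $\rho=0$. This is impossible by Proposition \ref{prop:final}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rc}]
Suppose that $M$ is not rationally connected. A very general fiber of $M\dashrightarrow Z$ is a saturated fiber of complex dimension $r=n-\dim Z$. By Theorem \ref{thm:pr}, $r>N\geq n-2$. Thus $\dim Z=1$ and $N=n-2$. The base $Z$ is not uniruled by \cite{GHS}, and so it is a curve of positive genus. Then the fibration is a morphism and $b_1(M)>0$. For threefolds, the condition $N\geq n-2$ is automatic.
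\end{proof}

\subsection{Proof of Theorem \ref{thm:conley}}
\label{sec:pf-conley}

Here $n=r+2$ and $N=r+1=n-1$. In particular, $M$ is weakly monotone.

Choose a compatible almost complex structure $J_X$ on $X$ which is integrable on a Darboux ball and generic outside it. A simple $J_X$-holomorphic sphere would have positive Chern number by the dimension formula, and hence Chern number at least $r+1\geq2$. By \cite{McD}, the manifold $X$ would then be rational or ruled. So there are no such spheres.

For the product almost complex structure on $M$, all holomorphic spheres lie in the fibers $\CP^r\times\{pt\}$, and they are regular. Consequently, the fiber over the center of the ball is saturated, and
\begin{equation}
\label{eq:QH}
\QH=\Ho^*(X;\F_p)\otimes\Lambda[H]\big/\big(H^{r+1}-T^{\lambda}\big),
\end{equation}
where $H$ is the hyperplane class and $\lambda$ is the area of a line. The inert class $\beta$ is the generator of $\Ho^4(X;\F_p)$.

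Suppose that $\varphi$ is strongly non-degenerate and has finitely many periodic points. By Proposition \ref{prop:final}, $\rho>0$. Take $c$ as in Lemma \ref{lemma:bars} and apply Corollary \ref{cor:factor}, using condition (ii). We obtain a fixed integer $k$ and, for every large $j$, a homogeneous class $y=[v]*[w]$.

We claim that $y$ is invertible and that $\val_0(y^{-1})$ is bounded from below independently of $j$. Since $\val_{-k}(y)\geq0$, we have $\val_0(y)\geq-Lk$ by (F4). By \eqref{eq:QH} and homogeneity,
\[
y=\kappa H^i+y',
\]
where $\kappa\in\Lambda$, $0\leq i\leq r$, and $y'$ belongs to the nilpotent ideal generated by $\Ho^{>0}(X;\F_p)$. Then $\beta*y=\kappa\,\beta*H^i$, and \eqref{eq:factor} shows that $\kappa\neq0$ and that $\val\kappa$ is bounded from above. As $H$ is invertible, $y^{-1}$ is given by a geometric series with a bounded number of terms, each of valuation bounded from below. This proves the claim.

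By (F4) again, there are a constant $A\geq 0$ independent of $j$ and a class $y''\in\Ho(C_k)$ which represents $T^Ay^{-1}$. Since $\Ho(C_0)$ has no torsion,
\[
y''\cdot[v]\cdot[w]=T^A\cdot1\quad\text{in }\Ho(C_0).
\]
We finish as in the proof of the bound on the boundary depth from \cite{KS}. Let $\tau\in\Ho(C_{k+q})$ be a torsion class. Then $[w]\cdot\tau$ is a torsion element of $\Ho(C_0)$, and hence zero. By (F2),
\[
T^A\tau=y''\cdot[v]\cdot\big([w]\cdot\tau\big)=0 .
\]
Since $\rho>0$, we conclude that $b(k+q)\leq A$ for all large $j$. This contradicts Lemma \ref{lemma:bars} and completes the proof of the theorem. \qed

\begin{Remark}
\label{rmk:limits}
The inequalities on $N$ are needed in Step 4 of the proof of Proposition \ref{prop:det}. When $r>N$, the estimate \eqref{eq:main} still holds, but it no longer forces an orbit with $m(x)=2n$. Without such an orbit, the zero-energy curves in Lemma \ref{lemma:max} have negative index and do not contribute to the product. When $N<n-1$ and $\rho>0$, the terms coming from the Floer differential can absorb the deficit in \eqref{eq:main}. Non-degeneracy is essential in Lemma \ref{lemma:max}: an orbit which is a degenerate maximum in some directions for positive iterations is a minimum in these directions for negative iterations.
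\end{Remark}

\end{document}
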